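\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\fd}{\mathfrak d}
\newcommand{\siso}{s_{\rm iso}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
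\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
{\Large\bf Global smoothing, Strichartz estimates and scattering for stochastic Schr\"odinger equations with arbitrary trapping}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{quote}
\noindent{\small{\bf Abstract.}
We prove that a localized linear multiplicative noise restores global dispersion for the Schr\"odinger equation in every trapping geometry. The metric is any smooth compactly supported perturbation of the Euclidean metric on $\R^d$, $d\ge3$. The noise may be conservative or not, its strength is arbitrary, and one Brownian motion with a generic spatial profile suffices. We obtain a global-in-time local smoothing estimate with the loss of one derivative, global Strichartz estimates with finite loss, polynomial decay of the time-averaged local mass, and almost sure scattering for all $L^2$ data. Without noise, no estimate with finite loss and no polynomial rate holds in this generality. The admissible range of Sobolev exponents is bounded below in terms of a Hardy constant for first integrals of the geodesic flow. This range, up to its endpoint, and the loss of one derivative are sharp for rotationally symmetric traps with isotropic noise. Applications are given to stochastic nonlinear Schr\"odinger equations and to open quantum systems.}
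\end{quote}

\section{Introduction and main results}

The subject of this paper is the long time behaviour of the stochastic Schr\"odinger equation
\begin{equation}\label{eq}
 dX=-iPX\,dt-\mu X\,dt+X\,dW,\qquad X(0)=X_0,
\end{equation}
on $\R^d$, $d\ge3$. Here $P=\sum_{k,l}D_ka^{kl}(x)D_l$ is elliptic and equals $-\Delta$ outside a ball, $D_k=-i\p_{x_k}$, and
\[
 W(t,x)=\sum_{j=1}^N\mu_je_j(x)\beta_j(t),\qquad \mu=\frac12\sum_{j=1}^Ne_j^2 .
\]
The $\beta_j$ are independent real Brownian motions on $(\Omega,\mathcal F,\PP)$, the $e_j$ are real functions, and the $\mu_j$ are complex numbers. We include the amplitudes in the $e_j$, so that $|\mu_j|=1$. In the {\it conservative case}, where all $\re\mu_j$ vanish, the noise is a real random potential. In the {\it non-conservative case}, \eqref{eq} describes a continuously observed particle \cite{BG}. See \cite{BD,BRZ} for the associated nonlinear equations.

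Zhang \cite{Zh} proved pathwise Strichartz and local smoothing estimates for a general class of such equations. These estimates hold on bounded time intervals, and they require the bicharacteristic flow to be non-trapping. Global estimates are known for $P=-\Delta$ when the noise decays in time \cite{HRZ} or is small \cite{FX,FXZ}. The scattering theory of \cite{FFFS} for the averaged equation requires the noise coefficients to be Kato smooth, with a small constant. For Markovian random perturbations of $-\Delta$, it has been known since \cite{Pi} that randomness can destroy bound states; see also \cite{BS}.

In the deterministic theory, trapping is a real obstruction. A single trapped ray rules out the gain of half a derivative \cite{Doi}. For several kinds of unstable trapping the loss is finite \cite{Da,CW}, and Strichartz estimates may survive \cite{BGH}. In general, however, one has only Burq's exponential resolvent bound and logarithmic local decay \cite{Bu,BuD}. Stable trapping shows that these cannot be improved \cite{Ra}: a wave of frequency $\lambda$ may stay in the trap for a time $e^{c\lambda}$.

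We show that noise of any strength changes this picture. With no assumption on the geodesic flow, we prove
\[
 \E\int_0^\infty\|\jx^{-1}X(t)\|_{H^{-1}}^2\,dt\le C|X_0|_2^2 .
\]
Thus the mean time spent in the trap at frequency $\lambda$ is $O(\lambda^2)$, which is the time needed for a diffusing momentum of size $\lambda$ to change direction. The estimate can be shifted by $s$ derivatives for $0\le s<s_*$, where $s_*>0$ does not depend on the strength of the noise. Strichartz estimates, polynomial decay and scattering follow. The restriction on $s$ reflects a second effect. The noise also accelerates the part of the wave that remains trapped, and high Sobolev norms may then tend to infinity.

\medskip
{\bf Notations.} We write $\jx=(1+|x|^2)^{1/2}$ and $2^*=2d/(d-2)$. The norm and inner product of $L^2(\R^d)$ are $|\cdot|_2$ and $\ip\cdot\cdot$, and $W^{s,q}=\langle D\rangle^{-s}L^q$. For operators, $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the operator, trace and Hilbert--Schmidt norms. We fix a Littlewood--Paley decomposition $1=\sum_\nu\psi_\nu(D)$, $\nu=1,2,4,\dots$, with $\psi_\nu=\psi(\cdot/\nu)$ for $\nu\ge2$. Initial data are deterministic; random initial data can be treated by conditioning.

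\section{Formulations of main results}\label{Sec-Main}

Let $\cZ=\R^d\times(\R^d\setminus\{0\})$, $p(x,\xi)=\sum a^{kl}(x)\xi_k\xi_l$ and $r=\sqrt p$. Let $\Phi_t$ be the Hamiltonian flow of $p$. The {\it trapped set} $K\subset\cZ$ is the union of its bounded trajectories, and $\pi(K)$ is the projection of $K$ to $\R^d$. We make two assumptions.

\begin{enumerate}
\item[(A0)] The matrix $a=(a^{kl})$ is smooth, real, symmetric and positive definite. The $e_j$ are smooth and real. Both $a-I$ and the $e_j$ are supported in a ball $B_{R_0}$.
\item[(A1)] {\it The noise distinguishes trapped trajectories.} The functions $e_j\circ\Phi_t$, $1\le j\le N$, $t\in\R$, separate the points of $K\cap\{p=1\}$. At each such point their differentials span $(\R^{2d})^*$.
\end{enumerate}

The set $K$ is closed and conic, and $\pi(K)\subset B_{R_0}$. By homogeneity, (A1) then holds at every energy. Assumption (A1) does not restrict the metric.

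\begin{example}\label{Ex-noise}
$(i)$. (A1) holds if $(e_1,\dots,e_N)$ embeds a neighbourhood of $\pi(K)$ in $\R^N$. Indeed, a trajectory is determined by its projection, and the same is true for the linearized flow.

$(ii)$. Let $N=1$, and let $B$ be an open ball containing $\supp(a-I)$. Then (A1) holds for a residual set of smooth functions $e_1$ supported in $\overline B$. See the Appendix.
\end{example}

The classical counterpart of the noise is a diffusion in momentum. Set
\[
 Y_j=-\nabla e_j(x)\cdot\nabla_\xi,\qquad \Delta_e=\sum_jY_j^2,\qquad \Gamma(u)=\sum_j|Y_ju|^2 .
\]
Let $\cH$ be the space of real $u\in H^1_{loc}(\cZ)$ which are $\Phi_t$-invariant and vanish a.e. outside $K$. Let $\alpha\in[0,\infty]$ be the supremum of the constants for which the Hardy inequality
\begin{equation}\label{hardy}
 \alpha^2\int u^2\,\Gamma(\log r)\,dxd\xi\le\int\Gamma(u)\,dxd\xi
\end{equation}
holds for all $u\in\cH$ with compact support in $\cZ$.

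\begin{theorem}\label{Thm-main}
Assume $(A0)$ and $(A1)$. There is $s_*\in(0,\infty]$, with
\[
 s_*\ge\frac\alpha2-\frac{d-2}4,
\]
which is unchanged when all $e_j$ are multiplied by the same nonzero constant, such that the following holds for the solutions of \eqref{eq}.

$(i)$. For $0\le s<s_*$ and $X_0\in H^s$,
\begin{equation}\label{main}
 \sup_{t\ge0}\E\|X(t)\|_{H^s}^2+\E\int_0^\infty\Big(\|\jx^{-1}X\|_{H^{s-1}}^2+\|X\|_{W^{s-2,2^*}}^2\Big)dt\le C\|X_0\|_{H^s}^2 .
\end{equation}

$(ii)$. If moreover $s\le1$, then for all $T>0$,
\[
 \frac1T\int_0^T\E|\jx^{-1}X(t)|_2^2\,dt\le CT^{-s}\|X_0\|_{H^s}^2 .
\]

$(iii)$. For every $X_0\in L^2$, the limit $X_+=\lim_{t\to\infty}e^{-it\Delta}X(t)$ exists in $L^2$ almost surely, and in $L^2(\Omega;L^2)$.
\end{theorem}

\begin{remark}
The proof also gives $\sup_t\|X(t)\|_{H^s}<\infty$ a.s. By interpolation, $X\in L^q(0,\infty;W^{s-4/q,\tilde q})$ a.s. whenever $q\ge2$ and $2/q=d(1/2-1/\tilde q)$. We do not claim that this Strichartz loss is optimal. Unlike those of \cite{Zh}, our estimates are in mean square, and null sets may depend on $X_0$.
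\end{remark}

If $K$ has measure zero, then $\cH=\{0\}$ and $s_*=\infty$. The bound on $s_*$ takes a simple form for {\it isotropic} noise, by which we mean that $\sum_j\nabla e_j\otimes\nabla e_j=a^{-1}$ on $\pi(K)$. By Nash's embedding theorem, every metric admits an isotropic noise satisfying (A1). Let $\nabla_v$ be the gradient along the fibres of $\{p=1\}$, which are unit spheres. With the Liouville measure, put
\[
 \Lambda=\inf\Big\{\int_{p=1}|\nabla_vu|^2:\ u\in\cH\text{ homogeneous of degree }0,\ \int_{p=1}u^2=1\Big\}.
\]
For isotropic noise and $u\in\cH$ we have $\Gamma(u)=|\p_ru|^2+r^{-2}|\nabla_vu|^2$. The radial Hardy inequality gives $\alpha^2\ge(d-2)^2/4+\Lambda$. Hence
\begin{equation}\label{siso}
 s_*\ge\siso,\qquad\text{where } \siso\ge0,\quad 2\siso(2\siso+d-2)=\Lambda .
\end{equation}
The same quadratic equation governs the exit time of Brownian motion from a cone \cite{DB}.

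\begin{example}\label{Ex-trap}
{\it A stable trap.} Let $a^{-1}=d\varrho^2+J(\varrho)^2d\theta^2$, $\theta\in\mathbb S^{d-1}$. We take $J=\sin$ near $[0,\pi/2]$, $J'<0$ on $(\pi/2,\varrho_1)$, $J'>0$ on $(\varrho_1,\infty)$, and $J'=1$ near infinity, with $J(\varrho_1)>0$. After a radial change of variables the metric is Euclidean outside a ball. The function $y=|x\wedge\xi|^2/p$ is a first integral, and
\[
 K=\{\varrho\le\varrho_1,\ y\ge y_0\},\qquad y_0=J(\varrho_1)^2\in(0,1).
\]
\end{example}

\begin{theorem}\label{Thm-sharp}
In Example \ref{Ex-trap}, let the noise be isotropic and satisfy $(A0)$, $(A1)$. Then $0<\siso<\infty$, and $\siso$ can be made arbitrarily small or large by the choice of $J$. Moreover:

$(i)$. For each $\sigma>\siso$ there are $X_0\in C_c^\infty$ and $c>0$ such that
\[
 \E|\jx^{-1}X(t)|_2^2\ge ct^{-\sigma}\quad(t\ge1),\qquad \lim_{t\to\infty}\E\|X(t)\|_{H^\sigma}^2=\infty .
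\]
Thus \eqref{main} holds for $0\le s<\siso$ and fails for $s>\siso$.

$(ii)$. The space $H^{s-1}$ in \eqref{main} cannot be replaced by $H^\sigma$ with $\sigma>s-1$. Without noise, the corresponding local estimate fails for all $s,\sigma\in\R$.
\end{theorem}

Let us describe the proof. The rescaling transformation of \cite{BRZ,Zh} treats the noise as a perturbation of the deterministic flow, whereas here the noise is the source of the estimates. We work with the Lindblad equation for the averaged density matrix. At frequency $1/h$ it must be followed during $h^{-3}$ crossings of the trap. The quantum--classical correspondence of \cite{HRR,GZ} does not reach this regime. In the notation of \cite{GZ}, it requires a coupling $\gamma\ge h^{1/3}$, while ours is $\gamma=h^2$. In fact the noise is smaller than the error in Egorov's theorem.

We therefore do not approximate the evolution. We apply the nonlinear functions $g\mapsto g/(g+k)$ to the time-integrated density matrix. An energy identity shows that the resulting operators almost commute with $e_j$ and with $e^{itP}$. By (A1) they are then bounded in a quantum Sobolev space. This gives strong compactness, using Egorov's theorem for bounded times only. Every high frequency limit is a first integral which satisfies Caccioppoli inequalities, and a Liouville theorem shows that it vanishes.

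Several ideas are borrowed. Truncation for equations with $L^1$ data goes back to \cite{BoG}. The Fourier splitting and the logarithmic estimate are those of Nash \cite{Na} and Moser \cite{Mo}; for quantum Sobolev inequalities see \cite{La}. The role of $H^1$ first integrals for diffusions with large drift is known from \cite{BHN,CKRZ}. Arguing by contradiction with semiclassical measures follows \cite{Bu2}, and frequency envelopes come from \cite{Ta}.

Section \ref{Sec-Pre} contains the operator identities. Section \ref{Sec-HF} studies high frequency limits. The theorems are proved in Section \ref{Sec-Proof} and applied in Section \ref{Sec-App}. Two geometric computations are left to the Appendix.

\section{Preliminary}\label{Sec-Pre}

\subsection{Deterministic estimates}

We use the following known results, valid for $d\ge3$.

\begin{enumerate}
\item[(D1)] (\cite{KY}) For $\sigma\in\R$, the operators $\jx^{-1}(-\Delta-z)^{-1}\jx^{-1}:H^{\sigma-1}\to H^\sigma$ are bounded uniformly in $z\notin\R$. Also $\|\jx^{-1}e^{it\Delta}u\|_{L^2(\R;H^{\sigma+1/2})}\le C\|u\|_{H^\sigma}$.
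\item[(D2)] (\cite[Ch.~XXX]{Ho}, and \cite{Bu,Bo} near zero energy) The wave operators of the pair $(P,-\Delta)$ exist and are unitary. For $M$ large and $\theta\in C_c^\infty(\R)$, the operators $\jx^{-M}\theta(P)(P-z)^{-1}\jx^{-M}$ are bounded on $L^2$ uniformly in $z\notin\R$.
\end{enumerate}
Statement (D2) needs no assumption on trapping, since the resolvent bound concerns bounded energies. By Plancherel's theorem in time \cite{Ka}, these resolvent bounds give the corresponding homogeneous, dual and retarded $L^2_t$ estimates. The homogeneous and retarded estimates also hold with the measure $e^{-\kappa t}dt$ on $(0,\infty)$, uniformly in $\kappa\ge0$.

For $0<\kappa\le1$ and a process $u$, set
\[
 \|u\|_{\kappa,\sigma}^2=\E\int_0^\infty e^{-\kappa t}\|u(t)\|_{H^\sigma}^2dt,\qquad\|u\|_\kappa=\|u\|_{\kappa,0}.
\]
All constants below are independent of $\kappa$. Fix $\chi_0,\chi\in C_c^\infty(\R^d;[0,1])$ with $\chi_0=1$ near $\overline{B}_{R_0}$ and $\chi=1$ near $\supp\chi_0$. The exterior part $Z=(1-\chi_0)X$ solves
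\begin{equation}\label{Z}
 \p_tZ=i\Delta Z+i[\Delta,\chi_0]X .
\end{equation}
Hence (D1) gives
\begin{equation}\label{ext}
 \|\jx^{-1}X\|_{\kappa,s-1}\le C\big(\|X_0\|_{H^s}+\|\chi X\|_{\kappa,s-1}\big).
\end{equation}

\subsection{The Lindblad equation}

Multiplication by $e_j$ is bounded on every $H^s$, so \eqref{eq} is globally well posed there. Put
\[
 \delta_jB=i[e_j,B],\qquad \cL^*B=i[P,B]+\frac12\sum_j\delta_j^2B .
\]
Each $\delta_j$ is a derivation which preserves self-adjointness. For symmetric $B$, It\^o's formula reads
\begin{equation}\label{ito}
 d\ip{BX}X=\ip{(\cL^*B)X}X\,dt+2\sum_j\re\ip{B\mu_je_jX}X\,d\beta_j .
\end{equation}
The drift does not depend on the $\mu_j$, which is why the conservative and non-conservative cases can be treated together. In particular $|X|_2^2$ is a martingale. The operator $\cL^*(1+P)^s$ has order $2s-2$, and its symbol decays rapidly in $x$. Thus
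\begin{equation}\label{drift}
 |\ip{\cL^*(1+P)^su}u|\le C\|\jx^{-1}u\|_{H^{s-1}}^2 .
\end{equation}
By induction on the integer $m$, it follows that
\begin{equation}\label{poly}
 \E\|X(t)\|_{H^m}^2\le C_m(1+t)^m\|X_0\|_{H^m}^2 .
\end{equation}

Let $X_0\in H^\infty$, and define
\[
 \rho_t=\E\big[\ip\cdot{X(t)}X(t)\big],\qquad G=\int_0^\infty e^{-\kappa t}\rho_t\,dt\ge0 .
\]
Then $\|BG^{1/2}\|_2=\|BX\|_\kappa$. By \eqref{poly}, $P^mGP^m$ is of trace class for all $m$, which justifies the computations below. From \eqref{ito},
\begin{equation}\label{green}
 \kappa G+i[P,G]-\frac12\sum_j\delta_j^2G=\rho_0,\quad\text{that is,}\quad \kappa\Tr(BG)-\Tr(G\cL^*B)=\ip{BX_0}{X_0}.
\end{equation}

The next lemma is the basic energy estimate. Let $w$ be either the constant $1$ or a real function in $C_c^\infty(0,\infty)$, and write $w$ also for $w(P)$. For $k>0$ set
\[
 g=wGw,\qquad Q=k(g+k)^{-1},\qquad A=1-Q=g(g+k)^{-1}.
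\]
Let $V=wG^{1/2}$, $V_j=(\delta_jw)G^{1/2}$ and $V_j'=(\delta_j^2w)G^{1/2}$. Put
\begin{gather*}
 M_j=V_jV^*+VV_j^*,\qquad M_j'=V_j'V^*+2V_jV_j^*+VV_j'^*,\qquad S_j=\delta_jM_j-\tfrac12M_j',\\
 \fd=|wX_0|_2^2+\sum_j\Big(\|V_j\|_2^2+\|V_j'\|_2^2+\|\jx^{-1}V\|_2\,\|\jx V_j'\|_2\Big).
\end{gather*}
For $w=1$ we simply have $\fd=|X_0|_2^2$.

\begin{lemma}\label{Lem-energy}
With $C$ depending only on $N$ and $\sup|e_j|$, the following holds.

$(i)$. $\|(g+k)^{1/2}\delta_jA\|_2^2\le C\fd$.

$(ii)$. $i[P,A]=T_1+T_2$ with $\|T_1\|_1+\|T_2\|_2^2\le C\fd/k$, and
\[
 \|[e^{itP},A]\|_2^2\le C(|t|+t^2)\,\fd/k .
\]

$(iii)$. If $0\le\Theta\in C_c^\infty(0,\infty)$ and $w=1$ near $\supp\Theta$, then, writing $\Theta$ for $\Theta(P)$,
\[
 k\sum_j\Tr\big(\Theta\,\delta_jA\,Q^{-1}\delta_jA\big)\le\ip{\Theta X_0}{X_0}+\frac12\sum_j\Tr\big((G-kA)\delta_j^2\Theta\big)+\sum_j\Tr(Q\Theta QS_j).
\]
\end{lemma}

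{\bf Proof.} The Leibniz rule gives $\delta_j^2g=w(\delta_j^2G)w+2S_j$. So \eqref{green} yields
\begin{equation}\label{eq-g}
 \kappa g+i[P,g]-\frac12\sum_j\delta_j^2g=w\rho_0w-\sum_jS_j .
\end{equation}
For any derivation $\delta$,
\[
 \delta Q=-k^{-1}Q(\delta g)Q,\qquad \delta^2Q=-k^{-1}Q(\delta^2g)Q+2\,\delta Q\,Q^{-1}\delta Q .
\]
Multiplying \eqref{eq-g} by $Q$ on both sides, we get
\begin{equation}\label{eq-A}
 i[P,A]=\sum_j\Big(\frac12\delta_j^2A+\delta_jA\,Q^{-1}\delta_jA\Big)+\frac1kQ\Big(w\rho_0w-\kappa g-\sum_jS_j\Big)Q .
\end{equation}
Since $VV^*=g$, we have $\|V^*B\|_2=\|g^{1/2}B\|_2$ for every $B$, and $\|V^*Q\|\le\sqrt k$. Since $Q^2gQ^2\le g$, also $\|\jx^{-1}Q^2V\|_2\le\|\jx^{-1}V\|_2$. Therefore
\[
 |\Tr M_j'|+|\Tr(Q^2M_j')|\le C\fd .
\]
The trace of \eqref{eq-g} now gives $\kappa\Tr g\le C\fd$.

$(i)$. Let $I=k\sum_j\Tr(\delta_jA\,Q^{-1}\delta_jA)=\sum_j\|(g+k)^{1/2}\delta_jA\|_2^2$. We have
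\[
 |\Tr(Q^2\delta_jM_j)|=|\Tr(\delta_j(Q^2)M_j)|\le2\big\|V^*(\delta_jQ)Q+V^*Q\,\delta_jQ\big\|_2\|V_j\|_2\le C\sqrt{I\fd}.
\]
The trace of \eqref{eq-A} thus gives $I\le C\fd+C\sqrt{I\fd}$, and $(i)$ follows.

$(ii)$. We sort the terms of \eqref{eq-A}, using
\[
 Q(\delta_jM_j)Q=\delta_j(QM_jQ)-(\delta_jQ)M_jQ-QM_j\,\delta_jQ .
\]
The operators $\delta_j^2A$, $k^{-1}\delta_j(QM_jQ)$ and $k^{-1}QV_j'V^*Q$ have Hilbert--Schmidt norm at most $C(\fd/k)^{1/2}$. The operators
\[
 \delta_jA\,Q^{-1}\delta_jA,\quad k^{-1}Q(w\rho_0w-\kappa g)Q,\quad k^{-1}(\delta_jQ)M_jQ,\quad k^{-1}QV_jV_j^*Q
\]
have trace norm at most $C\fd/k$. Together with their adjoints, these are all the terms. Finally, $D_t=e^{itP}Ae^{-itP}-A$ satisfies $\|D_t\|\le1$ and is the integral of conjugates of $T_1+T_2$. Hence $\|D_t\|_2^2\le|t|\,\|T_1\|_1+|t|\,\|T_2\|_2\|D_t\|_2$.

$(iii)$. Multiply \eqref{eq-A} by $k\Theta$ and take the trace. The left side vanishes, and the term containing $\rho_0$ has the favourable sign. It remains to note that, by \eqref{green},
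\[
 \kappa\Tr(\Theta QgQ)\le\kappa\Tr(\Theta G)=\ip{\Theta X_0}{X_0}+\frac12\sum_j\Tr(G\delta_j^2\Theta).
\]
\hfill$\square$

\subsection{Semiclassical notation}

Let $\Op(c)=c^w(x,hD)$ be the Weyl quantization, and set
\[
 \tau=(2\pi h)^d\Tr,\qquad \p_j=h^{-1}\delta_j .
\]
Then $\tau(\Op(c)^*\Op(c))=\int|c|^2$. Let $\Psi_c$ be the class of families $\Op(c_h)$ such that $c_h$ is bounded in $\mathscr S(\R^{2d})$ and is $O(h^\infty)$, in all Schwartz seminorms, outside a compact subset of $\cZ$. Such a family has principal symbol $c$ if $c_h=c+O(h)$ in $\mathscr S$.

We use the standard calculus \cite[Chs.~4, 11, 14]{Zw}. The class $\Psi_c$ is a $*$-algebra, and $\tau(|E|)=O(1)$ for $E\in\Psi_c$. It is stable under multiplication by $\jx$, $x_l$, $hD_l$, $h^2P$, $e_j$ and $w(h^2P)$, for $w\in C_c^\infty(0,\infty)$. It contains $e_jw(h^2P)$ and $\p_jw(h^2P)$. It is stable under $\p_j$, which acts on principal symbols as $Y_j$. By Egorov's theorem, for fixed $t$ it is stable under $E\mapsto e^{ithP}Ee^{-ithP}$, which acts on principal symbols by composition with $\Phi_t$.

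\section{High frequency limits}\label{Sec-HF}

In this section $\|\cdot\|_1$ and $\|\cdot\|_2$ are taken with respect to $\tau$. We consider sequences $h\to0$, $\kappa\in(0,1]$, $X_0\in H^\infty$, with the index suppressed. We assume that for some $C,M$ and all dyadic $\nu$,
\begin{equation}\label{temp}
 |\psi_\nu(D)X_0|_2^2+h^2\|\psi_\nu(D)\jx^{-1}X\|_\kappa^2\le C\big(h\nu+(h\nu)^{-1}\big)^M .
\end{equation}
Set $G_h=h^2(2\pi h)^{-d}G$. Let $E\in\Psi_c$ or $E=\jx^{-1}w(h^2P)$. Then $E\jx$ is bounded, and it is $O((h/\nu)^\infty)$ on frequencies $\nu$ not comparable to $1/h$. Hence
\begin{equation}\label{loc}
 \|EG_h^{1/2}\|_2=h\|EX\|_\kappa\le C_E .
\end{equation}
Similarly, $|w(h^2P)X_0|_2$ and $|EX_0|_2$ are bounded. Along a subsequence, there is therefore a Radon measure $f\ge0$ on $\cZ$ such that
\[
 \tau(EG_h)\to\int c\,df\qquad\text{for all $E\in\Psi_c$ with principal symbol $c$.}
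\]

\begin{lemma}\label{Lem-supp}
The measure $f$ is $\Phi_t$-invariant and supported in $K$.
\end{lemma}

{\bf Proof.} Let $b\in C_c^\infty(\cZ)$. The operator $h\cL^*\Op(b)\in\Psi_c$ has principal symbol $H_pb$. Multiplying \eqref{green} by $h^3$, we obtain $\int H_pb\,df=0$.

Next let $c\in C_c^\infty(\cZ)$ be such that the rays $\{x-t\xi:t\ge0\}$, $(x,\xi)\in\supp c$, avoid $\supp\chi_0$. By non-stationary phase, for every $m$ and $t\ge0$,
\[
 \|c(x,hD)e^{it\Delta}[\Delta,\chi_0]\|_{H^{-m}\to L^2}\le C_mh^m(1+t)^{-2}.
\]
The operator $c(x,hD)\chi_0$ is negligible as well. By \eqref{Z}, (D1) and \eqref{temp}, we get $\|c(x,hD)X\|_\kappa=O(1)$. Hence $\int|c|^2df=0$. By invariance, $f$ vanishes on the set of points which escape as $t\to-\infty$.

Finally, let $R\ge R_0$, and let $S$ be the compact set of points with $R^{-1}\le p\le R$ whose backward trajectory stays in $\{|x|\le R\}$. The sets $\Phi_{-t}S$ decrease with $t$, have the same measure, and their intersection lies in $K$. So $f(S\setminus K)=0$. Let $R\to\infty$. \hfill$\square$

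\begin{definition}
A {\it subsolution} is a function $0\le f\in L^1_{loc}(\cZ)$ such that $f_k:=f/(f+k)\in\cH$ for all $k>0$, and
\begin{equation}\label{sub}
 2k\int\Theta\,\frac{\Gamma(f_k)}{1-f_k}\le\int(f-kf_k)\,\Delta_e\Theta
\end{equation}
for all $k>0$ and all $\Theta=v(p)^2$ with $v\in C_c^\infty(0,\infty)$ real.
\end{definition}

This class is invariant under $f\mapsto cf(x,R\xi)$ for $c,R>0$. It does not change when the $e_j$ are multiplied by a common nonzero constant.

\subsection{Compactness}

\begin{proposition}\label{Prop-limit}
Assume \eqref{temp}, and that $|w(h^2P)X_0|_2\to0$ for every $w\in C_c^\infty(0,\infty)$. Then $f$ is absolutely continuous, and its density is a subsolution.
\end{proposition}

{\bf Proof.} Fix a real $w\in C_c^\infty(0,\infty)$. We write $w$ for both $w(h^2P)$ and $w(p)$, and likewise for other functions of the energy. Let $g=wG_hw$ and $A_k=g(g+k)^{-1}$. By \eqref{loc}, the quantity $\fd$ is bounded. Lemma \ref{Lem-energy}, at the level $k(2\pi h)^dh^{-2}$, gives
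\begin{equation}\label{b1}
 \|(g+k)^{1/2}\p_jA_k\|_2\le C,\qquad\|[e^{itP},A_k]\|_2^2\le C(|t|+t^2)h^2/k .
\end{equation}
In Steps 1, 2 and 4 it is important that the constants depend neither on $h$ nor on $k$. By Fourier inversion, for $v\in C_c^\infty(0,\infty)$,
\begin{equation}\label{b2}
 \|[v(h^2P),A_k]\|_2\le Ch^2k^{-1/2}.
\end{equation}
Since $A_k^2\le A_k\le g/k$, we also have, for $E\in\Psi_c$,
\begin{equation}\label{b3}
 \|EA_k\|_2^2\le\tau(EA_kE^*)\le C_E/k .
\end{equation}

{\it Step 1. Commutators.} Let $\mathcal B$ be the set of real $b\in C_c^\infty(\cZ)$ such that
\[
 \|[\Op(b),A_k]\|_2\le C_bhk^{-1/2}\qquad\text{for all }h,k .
\]
We claim that each $z\in K$ has a neighbourhood $U_z$ with $C_c^\infty(U_z;\R)\subset\mathcal B$.

By \eqref{b3}, we may replace $\Op(b)$ by any element of $\Psi_c$ with principal symbol $b$. Taking $e^{ithP}e_jv(h^2P)e^{-ithP}$ and using \eqref{b1} and \eqref{b2}, we see that
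\begin{equation}\label{gen}
 v(p)\,e_j\circ\Phi_t\in\mathcal B .
\end{equation}

Now let $b=(b_1,\dots,b_m)\in\mathcal B^m$, $E_l=\Op(b_l)$ and $H\in C_c^\infty(\R^m;\R)$. Put
\[
 T=(2\pi)^{-m}\int\widehat H(\theta)\,e^{i\theta_1E_1}\cdots e^{i\theta_mE_m}\,d\theta .
\]
Since $\|[e^{i\theta_lE_l},A_k]\|_2\le|\theta_l|\,\|[E_l,A_k]\|_2$, we have $\|[T,A_k]\|_2\le Chk^{-1/2}$. By Duhamel's formula, $e^{i\theta_lE_l}-\Op(e^{i\theta_lb_l})$ is $O(h)$ in operator norm, with polynomial growth in $\theta_l$. So $T=\Op(H\circ b)+O(h)$, and
\[
 \Op(b_1^2\,H\circ b)=E_1TE_1+hE_1T'E_1+hE',\qquad\|T'\|\le C,\quad E'\in\Psi_c .
\]
The last two terms are controlled by \eqref{b3}. Hence $b_1^2\,H\circ b\in\mathcal B$.

Fix $z\in K$. By (A1), some $e_j\circ\Phi_t$ has nonzero derivative in the direction $H_p(z)$. So the $e_j$ do not all vanish on any trapped trajectory. Passing to limit points, they do not all vanish on any half of it either. In contrast, they all vanish on some half of each trajectory outside $K$. Together with (A1), this shows that the functions \eqref{gen} separate $z$ from every other point of $\cZ$.

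Choose $b_1$ of the form \eqref{gen} with $b_1(z)\ne0$. Since $\supp b_1$ is compact, we can add finitely many functions \eqref{gen} so that $b$ is an immersion at $z$ and $b^{-1}(b(z))=\{z\}$. Every real smooth function supported close enough to $z$ is then of the form $b_1^2\,H\circ b$. This proves the claim.

{\it Step 2. Sobolev bound.} Let $b\in C_c^\infty(U_z;\R)$ and $\Pi=\Op(b)$. Let $c$ be the Weyl symbol of $\Pi A_k\Pi$. For a linear function $\ell$ on $\R^{2d}$, the operator $\frac ih[\Op(\ell),\Pi A_k\Pi]$ has symbol exactly $\{\ell,c\}$. Expand this commutator. The two terms containing $[\Op(\ell),\Pi]$ are estimated by \eqref{b3}. In the third term, $\ell$ may be cut off to $U_z$ up to a negligible error, and Step 1 applies. Thus
\begin{equation}\label{H1}
 \|c\|_{H^1(\R^{2d})}\le Ck^{-1/2}.
\end{equation}
Similarly $\|\ell c\|_{L^2}\le Ck^{-1/2}$, since $2\ell c$ is the symbol of the anticommutator.

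Each value of $\widehat c$ is the $\tau$-trace of $\Pi A_k\Pi$ times a unitary operator. Hence $|\widehat c\,|\le\tau(\Pi A_k\Pi)\le C/k$. Splitting the integral of $|\widehat c\,|^2$ at radius $R=k^{1/(2d+2)}$, we get
\[
 \|c\|_{L^2}^2\le C(R^{2d}k^{-2}+R^{-2}k^{-1})\le Ck^{-1-\frac1{d+1}} .
\]
Using Step 1 again, we conclude that
\begin{equation}\label{nash}
 k\|A_k\Pi^2\|_2^2\le C\big(k^{-\frac1{d+1}}+h^2\big).
\end{equation}

{\it Step 3. Strong convergence.} Say that a norm bounded family $T$ {\it has symbol} $\mathsf t\in L^\infty$ if
\[
 \|T\Op(b)-\Op(\mathsf tb)\|_2\to0\qquad\text{for all }b\in L^2(\R^{2d}).
\]
It suffices to test $b\in C_c^\infty(\cZ)$. This property is preserved by sums, products and uniform limits. For self-adjoint $T$, it is therefore preserved by the continuous functional calculus. It implies $\tau(TE)\to\int\mathsf tc$ for $E\in\Psi_c$ with principal symbol $c$.

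Along a subsequence, $\tau(A_1\Op(b))\to\int\mathsf ab$ for all $b\in C_c^\infty(\cZ)$, with $0\le\mathsf a\le1$. For $b$ as in Step 2, Rellich's theorem shows that the symbol of $\Pi A_1\Pi$ converges in $L^2$. Its limit is $b^2\mathsf a$, which thus lies in $H^1$. By Step 1,
\[
 \|A_1\Op(b^2)-\Op(\mathsf ab^2)\|_2\to0 .
\]
If instead $b$ is supported outside $K$, then $\tau(\Pi A_1\Pi)\le\tau(\Pi g\Pi)\to0$ by Lemma \ref{Lem-supp}. So $\mathsf a=0$ outside $K$, and the same convergence holds. The squares of these two kinds of functions span $C_c^\infty(\cZ)$. Hence $A_1$ has symbol $\mathsf a$. By \eqref{b1} and Egorov's theorem, $\mathsf a$ is invariant, so $\mathsf a\in\cH$. By the functional calculus, $A_k$ has symbol
\[
 \mathsf a_k=\frac{\mathsf a}{\mathsf a+k(1-\mathsf a)}\in\cH .
\]

{\it Step 4. Absence of concentration.} Since $g-kA_k=gA_k\ge0$, the measure $m_k=w^2f-k\mathsf a_k\,dxd\xi$ is nonnegative. As $k\to\infty$ it decreases to an invariant measure $m_\infty$ supported in $K$. We show that $m_\infty=0$.

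Let $z\in K$ be a point where some $e_j\ne0$. Take $\Pi=\Op(b)$ as in Step 2, with $b(z)\ne0$, and put $E=e_j\Pi^2$. Let $k_0$ be dyadic, and let $k_1$ be a dyadic number comparable to $h^{-d-2}$. The spectral theorem gives
\[
 gA_{k_0}\le C\sum_{k_0\le k\le k_1,\ k\text{ dyadic}}kA_k^2+CgA_{k_1}^2 .
\]
Since $E-\Pi^2e_j\in h\Psi_c$, the bound \eqref{nash} also holds for $k\|A_kE\|_2^2$. For the last term, \eqref{b3} gives
\[
 \|A_{k_1}\Pi^2\|\le(2\pi h)^{-d/2}\|A_{k_1}\Pi^2\|_2\le Ch .
\]
Therefore, by \eqref{b1} and \eqref{loc},
\[
 \|g^{1/2}A_{k_1}E\|_2\le C\|g^{1/2}[A_{k_1},e_j]\|_2+\|g^{1/2}e_j\|_2\,\|A_{k_1}\Pi^2\|\le Ch .
\]
Altogether,
\[
 \tau(E^*gA_{k_0}E)\le Ck_0^{-\frac1{d+1}}+Ch^2\log(1/h).
\]
Letting $h\to0$ and then $k_0\to\infty$, we get $\int e_j^2b^4\,dm_\infty=0$. Every trapped trajectory contains such a point $z$, so $m_\infty=0$.

Thus $w^2f$ has the density $\mathsf a/(1-\mathsf a)$. As $w$ is arbitrary, $f$ is a function and $f_k\in\cH$. Moreover $\mathsf a_k=f_k$ wherever $w=1$. Since $\mathsf a$ is determined by $f$, no further subsequence was needed in Step 3.

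{\it Step 5. The limiting inequality.} Fix $k$ and $\Theta=v^2$, and choose $w=1$ near $\supp v$. Write $A=A_k$ and $Q=1-A$. From now on $V,V_j,V_j'$ and $S_j$ are formed with $G_h,\p_j$ in place of $G,\delta_j$. Lemma \ref{Lem-energy}$(iii)$ becomes
\begin{equation}\label{pre}
 k\sum_j\|Q^{-1/2}(\p_jA)v\|_2^2\le o(1)+\frac12\sum_j\tau\big((G_h-kA)\p_j^2\Theta\big)+\sum_j\tau(Q\Theta QS_j).
\end{equation}
The middle term on the right tends to $\frac12\int(f-kf_k)\Delta_e\Theta$. For real $c\in C_c^\infty(\cZ)$,
\[
 \|Q^{-1/2}(\p_jA)v\|_2^2\ge2\re\tau\big(\Op(c)(\p_jA)v\big)-\tau\big(\Op(c)Q\Op(c)\big).
\]
Moving $\p_j$ onto $v\Op(c)$, we see that the right side tends to $\int\big(2cvY_jf_k-c^2(1-f_k)\big)$. The supremum over $c$ is $\int\Theta|Y_jf_k|^2/(1-f_k)$. So \eqref{sub} follows once we show that the last term of \eqref{pre} tends to zero.

Let $E$ be one of $\p_jw$, $e_j\p_jw$, $\p_j^2w$. Choose $\tilde v\in C_c^\infty(0,\infty)$ with $\tilde v=1$ near $\supp w'$ and $\tilde v\Theta=0$. Then $(1-\tilde v)E$ is negligible, and $\Theta Q\tilde v=-[\Theta,A]\tilde v$. By \eqref{b2} and \eqref{loc},
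\begin{equation}\label{edge}
 \|\Theta QE\|_2+\|\Theta QEG_h^{1/2}\|_1=O(h^2).
\end{equation}

We also need $\|\Theta QV_j\|_2\to0$. Let $\tilde g$ and $\tilde A_l$ be formed with a cutoff $\tilde w$ equal to $1$ near $\supp w$. Since $\tilde g\le l+\tilde g\tilde A_l$, we have, with $E=\p_jw$,
\[
 \|\Theta QV_j\|_2^2\le l\|\Theta QE\|_2^2+C\tau(E\tilde g\tilde A_lE^*)+o(1).
\]
By Step 4 applied to $\tilde w$, the upper limit is at most $C\int|Y_jw|^2f^2/(f+l)$. This tends to zero as $l\to\infty$, as required.

Now expand
\begin{align*}
 -\tau(Q\Theta QS_j)={}&2\re\tau\big(V^*(\p_jQ)\,\Theta QV_j\big)+\tau\big(V_j^*Q\,\Theta QV_j\big)\\
 &+2\re\tau\big(V^*Q\,\p_j(\Theta Q)V_j\big)+\re\tau\big(V^*Q\,\Theta QV_j'\big).
\end{align*}
The first line tends to zero, because $\|V^*\p_jQ\|_2$ and $\|V_j\|_2$ are bounded. In the second line, $\|V^*Q\|\le\sqrt k$ and
\[
 \p_j(\Theta Q)V_j=\frac ih\big(e_j\Theta QV_j-\Theta Qe_jV_j\big).
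\]
So that line is $O(h)$ by \eqref{edge}. \hfill$\square$

\subsection{A Liouville theorem}

\begin{proposition}\label{Prop-Liou}
There is $s_0>0$, unchanged when the $e_j$ are multiplied by a common nonzero constant, with the following property. Let
\[
 0\le s<s_*:=\max\Big\{s_0,\ \frac\alpha2-\frac{d-2}4\Big\}.
\]
Then there is $\ve>0$ such that every subsolution satisfying
\begin{equation}\label{growth}
 \int_{R\le r\le2R}f\le CR^{2-2s}(R+R^{-1})^\ve\qquad\text{for all }R>0
\end{equation}
vanishes identically.
\end{proposition}

{\bf Proof.} By a {\it shell} we mean a set $\{R_1\le r\le R_2\}$ with $0<R_1<R_2<\infty$.

{\it Step 1. Coercivity and integrability.} Let $S$ be a shell and $u\in\cH$. By (A1) and compactness, finitely many of the Hamiltonian vector fields of the $e_j\circ\Phi_t$ span $\R^{2d}$ on $K\cap S$. By invariance, $\{e_j\circ\Phi_t,u\}=(Y_ju)\circ\Phi_t$. Also $u$ and $\nabla u$ vanish a.e. outside $K$, and $\Phi_t$ preserves $S$ and Lebesgue measure. The Poincar\'e and Sobolev inequalities now give
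\begin{equation}\label{coer}
 \|u\|_{H^1(S)}^2+\|u\|_{L^{2d/(d-1)}(S)}^2\le C_S\int_S\Gamma(u).
\end{equation}

Let $S'$ be a shell containing $S$ in its interior. For $1\le q\le2$ we have $f-kf_k=f^2/(f+k)\le k^{1-q}f^q$. So \eqref{sub} and \eqref{coer} give
\[
 |\{f>k\}\cap S|^{\frac{d-1}d}\le Ck^{-q}\int_{S'}f^q .
\]
This improves $L^q(S')$ to weak $L^{qd/(d-1)}(S)$. After finitely many iterations on intermediate shells,
\begin{equation}\label{RH}
 \|f\|_{L^2(S)}\le C\|f\|_{L^1(S')}.
\end{equation}

{\it Step 2. The range $s<\alpha/2-(d-2)/4$.} Multiply \eqref{sub} by $k$ and let $k\to\infty$. Since $kf_k\to f$ in $L^2_{loc}$, we get $f\in\cH$ and $2\int v^2\Gamma(f)\le\int f^2\Delta_e(v^2)$. After an integration by parts, this reads
\begin{equation}\label{cacc}
 \int\Gamma(vf)\le\int f^2\,\Gamma(v).
\end{equation}
Put $\gamma=2s+(d-2)/2<\alpha$, and choose $\ve$ with $\gamma+2\ve<\alpha$. Let $v=r^\gamma/(r^{2\ve}+r^{-2\ve})$. By \eqref{RH}, scaling and \eqref{growth},
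\[
 \int_{R\le r\le2R}f^2\le CR^{4-4s-d}(R+R^{-1})^{2\ve}.
\]
Hence $\int v^2f^2r^{-2}<\infty$, and $I=\int v^2f^2\,\Gamma(\log r)$ is finite. Let $v_n$ be $v$ multiplied by dyadic cutoffs at $r\sim2^{\pm n}$. By \eqref{cacc},
\[
 \limsup_n\int\Gamma(v_nf)\le\int f^2\Gamma(v)\le(\gamma+2\ve)^2I .
\]
Comparing with \eqref{hardy} gives $I=0$. Then $\int\Gamma(v_nf)\to0$, and $f=0$ by \eqref{coer}.

{\it Step 3. A lower bound for the flux.} Fix $\Theta=v^2$, where $v$ is a function of $r$ which equals $1$ on $[1,2]$ and is supported in $[1/2,4]$. Let $S=\{1\le r\le2\}$ and $S'=\{1/2\le r\le4\}$. Put $\zeta=\int f\Delta_e\Theta$. Letting $k\to0$ in \eqref{sub} shows that $\zeta\ge0$. We claim that for each $\eta>0$ there is $C_\eta$ such that every subsolution satisfies
\begin{equation}\label{hopf}
 \int_Sf\le\eta\int_{S'}f+C_\eta\int f\Delta_e\Theta .
\end{equation}

Normalize $\int_{S'}f=1$. The left side of \eqref{sub} equals $2k^2\int\Theta(f+k)^{-3}\Gamma(f)$. Integrate \eqref{sub} against $k^{-2}dk$ over $(k_0,\infty)$. With $u=\log(1+f/k_0)$, which lies in $\cH$ since $f\in\cH$, we obtain
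\[
 \int v^2\Gamma(u)\le\frac\zeta{k_0}-\int u\,\Delta_e(v^2)\le\frac\zeta{k_0}+\frac12\int v^2\Gamma(u)+2\int_K\Gamma(v).
\]
Suppose $\zeta\le k_0$. Then $\int_Su^2\le C$ by \eqref{coer}. With \eqref{RH}, we get for every $\theta>0$
\[
 \int_Sf\le\theta|K\cap S|+C|\{f>\theta\}\cap S|^{1/2}\le C\theta+\frac C{\log(1+\theta/k_0)} .
\]
Choose $\theta$, and then $k_0$, so small that this is at most $\eta$. If instead $\zeta>k_0$, then $\int_Sf\le1\le\zeta/k_0$. This proves \eqref{hopf}.

{\it Step 4. Small $s$.} Let $s,\ve\le1$ and $\omega(R)=R^{2s}/(R^{2\ve}+R^{-2\ve})$. By \eqref{growth}, $I'=\int f\omega(r)r^{-2}$ is finite. Apply \eqref{hopf} to $f(x,R\xi)$, multiply by $R^{d-2}\omega(R)$, and integrate against $dR/R$. This gives
\[
 I'\le C\eta I'+CC_\eta\int f\Delta_e\tilde\omega,\qquad\tilde\omega(r)=\int_0^\infty\Theta(t)\,\omega(r/t)\,\frac{dt}t,
\]
with $C$ independent of $s$ and $\ve$. We have $|r\tilde\omega'|+|r^2\tilde\omega''|\le C(s+\ve)\omega$, so the last integral is at most $C(s+\ve)I'$. Fix $\eta$ with $C\eta\le1/2$. If $s+\ve$ is small enough, then $I'=0$. This defines $s_0$. The property obtained refers only to the class of subsolutions, so the same $s_0$ serves for all amplitudes. \hfill$\square$

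\section{Proof of main results}\label{Sec-Proof}

\subsection{The homogeneous smoothing estimate}

We first obtain the estimate up to a lower order term.

\begin{lemma}\label{Lem-high}
For $0\le s<s_*$ and $X_0\in H^\infty$,
\[
 \|\jx^{-1}X\|_{\kappa,s-1}\le C\big(\|X_0\|_{H^s}+\|\chi X\|_{\kappa,-2}\big).
\]
\end{lemma}

{\bf Proof.} For dyadic $\lambda$ set
\begin{gather*}
 x_\lambda=\lambda^{2s}|\psi_\lambda(D)X_0|_2^2,\qquad y_\lambda=\lambda^{2s-2}\|\psi_\lambda(D)\jx^{-1}X\|_\kappa^2,\\
 y_\lambda^0=\lambda^{2s-2}\|\psi_\lambda(D)\chi X\|_\kappa^2 .
\end{gather*}
With $\ve$ from Proposition \ref{Prop-Liou}, let $\tilde y_\lambda=\sum_\nu\min(\lambda/\nu,\nu/\lambda)^\ve y_\nu$, and define $\tilde x_\lambda$ in the same way. Multiplication by $\chi\jx$ is almost diagonal in frequency, so $y^0_\lambda\le C\tilde y_\lambda$. We claim that for each $\eta>0$ there is $C_\eta$ such that
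\begin{equation}\label{env}
 y_\lambda^0\le\eta\tilde y_\lambda+C_\eta\tilde x_\lambda\qquad\text{for }\lambda\ge C_\eta .
\end{equation}

Otherwise there are sequences $\lambda=1/h\to\infty$, $\kappa$ and $X_0$, normalized by $\tilde y_\lambda=\lambda^{2s}$, such that $y^0_\lambda>\eta\lambda^{2s}$ and $\tilde x_\lambda=o(\lambda^{2s})$. With $R=h\nu$, it follows that
\begin{align*}
 h^2\|\psi_\nu(D)\jx^{-1}X\|_\kappa^2&\le R^{2-2s}(R+R^{-1})^\ve,\\
 |\psi_\nu(D)X_0|_2^2&\le o(1)R^{-2s}(R+R^{-1})^\ve .
\end{align*}
By Proposition \ref{Prop-limit}, the limit $f$ is a subsolution. It satisfies \eqref{growth}, so $f=0$. But $\int\psi(\xi)^2\chi(x)^2f\ge\eta$. This contradiction proves \eqref{env}.

Summing \eqref{env} over $\lambda$ gives
\[
 \|\chi X\|_{\kappa,s-1}^2\le C\eta\|\jx^{-1}X\|_{\kappa,s-1}^2+C_\eta'\big(\|X_0\|_{H^s}^2+\|\chi X\|_{\kappa,-2}^2\big).
\]
All these norms are finite by \eqref{poly}. Insert this in \eqref{ext} and take $\eta$ small. \hfill$\square$

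\medskip
The lower order term is removed by the following lemma. It needs no smallness of the noise.

\begin{lemma}\label{Lem-low}
If along a sequence $|X_0|_2\to0$ and $\|\jx^{-1}X\|_{\kappa,-1}\le1$, then $\|\chi X\|_{\kappa,-2}\to0$.
\end{lemma}

{\bf Proof.} Apply Lemma \ref{Lem-energy} with $w=1$ and $k=1$, so that $A=G(G+1)^{-1}$ and $\fd\to0$. Then
\begin{equation}\label{small}
 \|G^{1/2}[e_j,A]\|+\|[P,A]\|\to0 .
\end{equation}
The hypothesis gives $|G^{1/2}\phi|_2\le\|\jx\phi\|_{H^1}$.

We first show that $A\to0$ strongly. Let $\phi\in L^2$ and $\eta>0$. By (D2), there is $\phi_0$ with $\widehat\phi_0\in C_c^\infty(\R^d\setminus\{0\})$ such that $\phi_T=e^{-iT\Delta}\phi_0$ satisfies $|e^{iTP}\phi-\phi_T|_2\le\eta$ for large $T$. For fixed large $T$, \eqref{small} and $A\le G$ give
\[
 \ip{A\phi}\phi\le2\eta^2+2|G^{1/2}\phi_T|_2^2+o(1).
\]
By \eqref{Z},
\[
 \ip{X(t)}{\phi_T}=\ip{\chi_0X(t)}{\phi_T}+\ip{e^{i(t+T)\Delta}Z(0)}{\phi_0}+\int_0^t\ip{i[\Delta,\chi_0]X(t')}{\phi_{T+t-t'}}\,dt' .
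\]
On compact sets, $\phi_T$ and its derivatives are $O(T^{-2})$. So (D1) and Young's inequality yield
\[
 |G^{1/2}\phi_T|_2\le C_{\phi_0}(T^{-1}+|X_0|_2).
\]
Passing to the limit along the sequence, then letting $T\to\infty$ and $\eta\to0$, we get $\ip{A\phi}\phi\to0$. Since $A^2\le A$, also $A\phi\to0$.

Next, for $\phi\in\mathscr S$ write
\[
 G^{1/2}e_j\phi=G^{1/2}Qe_j\phi+G^{1/2}[A,e_j]\phi+G^{1/2}e_jA\phi .
\]
The first term tends to zero because $GQ^2\le A$, and the second by \eqref{small}. The norm of the third is at most
\[
 C|(1+P)A\phi|_2\le C|A(1+P)\phi|_2+C\|[P,A]\|\,|\phi|_2\to0 .
\]
Thus $\E\int_0^\infty e^{-\kappa t}|\ip{e_jX}\phi|^2dt\to0$. By Rellich's theorem, for each $\eta>0$ there are finitely many $\phi_l\in\mathscr S$ such that
\[
 \|u\|_{H^{-2}}^2\le\eta\|u\|_{H^{-1}}^2+\sum_l|\ip u{\phi_l}|^2
\]
for all $u$ supported in $B_{R_0}$. Hence $\|e_jX\|_{\kappa,-2}\to0$.

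Finally, for $\theta\in C_c^\infty(\R)$,
\begin{equation}\label{duh}
 e^{itP}\theta(P)X(t)=\theta(P)X_0-\int_0^te^{it'P}\theta(P)\mu X\,dt'+\sum_j\mu_j\int_0^te^{it'P}\theta(P)e_jX\,d\beta_j .
\end{equation}
By (D2) and It\^o's isometry,
\[
 \|\chi\theta(P)X\|_\kappa\le C_\theta\Big(|X_0|_2+\sum_j\|e_jX\|_{\kappa,-2}\Big)\to0 .
\]
If $\theta=1$ near $0$, then $\|\chi(1-\theta(P/R^2))X\|_{\kappa,-2}\le C/R$. Letting $R\to\infty$ finishes the proof. \hfill$\square$

\medskip
Lemmas \ref{Lem-high} and \ref{Lem-low} exclude a sequence with $\|\jx^{-1}X\|_{\kappa,s-1}=1$ and $\|X_0\|_{H^s}\to0$. Letting $\kappa\to0$ and using density, we conclude that
\begin{equation}\label{hom}
 \E\int_0^\infty\|\jx^{-1}X\|_{H^{s-1}}^2dt\le C\|X_0\|_{H^s}^2,\qquad0\le s<s_* .
\end{equation}

\subsection{Inhomogeneous estimates and scattering}

\begin{proposition}\label{Prop-inh}
Let $0\le s<s_*$. Let $X$ solve \eqref{eq} with an additional term $F\,dt$, where $F$ is progressively measurable, and suppose that
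\[
 \cN:=\|X_0\|_{H^s}^2+\E\int_0^\infty\|F\|_{H^s}\|X\|_{H^s}dt+\E\Big(\int_0^\infty\|F\|_{H^s}dt\Big)^2<\infty .
\]
Then the left side of \eqref{main} is at most $C\cN$, and
\begin{equation}\label{weak}
 \PP\Big(\sup_{t\ge0}\|X(t)\|_{H^s}^2\ge R\Big)\le C\cN/R .
\end{equation}
If $s>0$, then $e^{-it\Delta}X(t)$ converges in $L^2$ almost surely, and in $L^2(\Omega;L^2)$.
\end{proposition}

{\bf Proof.} Let $q(u)=\|\jx^{-1}u\|_{H^{s-1}}^2$, and let $X^u$ be the homogeneous solution with datum $u$. By \eqref{hom}, $\mathcal E(u)=\E\int_0^\infty q(X^u)dt$ is a bounded nonnegative Hermitian form on $H^s$. The Markov property gives
\[
 \E\,\mathcal E(X^u(t))=\mathcal E(u)-\E\int_0^tq(X^u)\,dt' .
\]
Differentiating at $t=0$, we see that for $u\in H^{s+2}$ the drift in It\^o's formula for $\mathcal E$ equals $-q(u)$. For the inhomogeneous equation it follows that
\[
 \E\,\mathcal E(X(t))+\E\int_0^tq(X)\,dt'=\mathcal E(X_0)+2\re\E\int_0^t\mathcal E(F,X)\,dt' .
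\]
This holds first for frequency truncated $X_0$ and $F$, and then in general by approximation. Hence $\E\int_0^\infty q(X)dt\le C\cN$.

By \eqref{ito}, \eqref{drift} and localization, $\E\|X(\zeta)\|_{H^s}^2\le C\cN$ for every bounded stopping time $\zeta$. This gives the $H^s$ bound and \eqref{weak}.

For the Strichartz norm, the part $\chi_0X$ is controlled by the embedding $H^{s-1}\subset W^{s-2,2^*}$. The part $Z$ solves \eqref{Z} with the extra source $(1-\chi_0)F$. The term $[\Delta,\chi_0]X$ has compact support, so its norm in $W^{s-2,2d/(d+2)}$ is at most $Cq(X)^{1/2}$. The endpoint estimate of \cite{KT} now applies.

Finally, add the term coming from $F$ to \eqref{duh}. All the integrals converge as $t\to\infty$, almost surely and in mean square. For the term with $\mu X$, this is the dual Kato estimate from (D2). The stochastic integrals are martingales bounded in $L^2(\Omega;L^2)$, because $|\theta(P)e_jX|_2^2\le C_\theta\,q(X)$. If $s>0$ and $\theta=1$ near $0$, then
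\[
 |(1-\theta(P/R^2))X|_2\le CR^{-s}\|X\|_{H^s},
\]
which is small uniformly in time, in both senses. So $e^{itP}X(t)$ converges. By (D2), $e^{-it\Delta}e^{-itP}$ converges strongly, and the claim follows. \hfill$\square$

\medskip
{\bf Proof of Theorem \ref{Thm-main}.} Part $(i)$ is Proposition \ref{Prop-inh} with $F=0$. Part $(ii)$ follows from $(i)$, H\"older's inequality and
\[
 |u|_2^2\le\|u\|_{H^{s-1}}^{2s}\|u\|_{H^s}^{2-2s}.
\]
Since $s_*>0$, part $(iii)$ holds for $X_0\in H^\infty$. For two solutions $X$ and $X'$, the process $|X-X'|_2^2$ is a martingale. So as $X_0'\to X_0$ in $L^2$, we have $\sup_t\E|X-X'|_2^2\to0$, and $\sup_t|X-X'|_2\to0$ in probability. This extends $(iii)$ to $L^2$. \hfill$\square$

\subsection{Sharpness}

{\bf Proof of Theorem \ref{Thm-sharp}.} We work in the region $\{\varrho<\varrho_1,\ y>y_0\}$. On $\{p=1\}$, rotation invariant functions are periodic along the flow. The period $T(y)$ is smooth, and it is constant near $y=1$, where the metric is round. Each level set of $y$ is a single orbit modulo rotations. So the time average $\bar u$ of a rotation invariant function $u$ is its conditional expectation given $y$.

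Let $\mathsf m(y)dy$ and $\mathsf n(y)dy$ be the images under $y$ of the Liouville measure and of $|\nabla_vy|^2$ times that measure. If $\Delta_v$ is the Laplacian of the fibres, integration by parts gives
\[
 \overline{\Delta_v\,\eta(y)}=\mathcal A\eta:=\mathsf m^{-1}(\mathsf n\eta')' .
\]
The statements on the size of $\siso$ follow from Lemma \ref{Lem-SL}$(i)$ in the Appendix.

$(i)$. Fix $s$ with $\siso<s<\min\{\sigma,\siso+1/2\}$, and put $\Lambda'=2s(2s+d-2)>\Lambda$. Lemma \ref{Lem-SL}$(ii)$ provides a smooth $\eta\ge0$, supported in $(y_0,1]$, with $\eta(1)>0$ and $\mathcal A\eta+\Lambda'\eta\ge0$. Let $b_0=r^{2s}\eta(y)$ on $\{\varrho<\varrho_1\}$, extended by zero. By isotropy,
\[
 \overline{\Delta_eb_0}=r^{2s-2}(\mathcal A\eta+\Lambda'\eta)\ge0 .
\]
Let $u=\frac12(\overline{\Delta_eb_0}-\Delta_eb_0)$. On $\{p=1\}$ define $b_1=T^{-1}\int_0^Tt\,u\circ\Phi_t\,dt$, and extend it homogeneously of degree $2s-3$. Then $b_1$ is smooth and $H_pb_1=u$.

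The operator $P$ commutes with the angular Laplacian $\Delta_\theta$. Extend $\eta$ smoothly beyond $1$, and set
\[
 B_0=\chi_1(1+P)^s\,\eta\big(-\Delta_\theta(1+P)^{-1}\big)\,\chi_1 .
\]
Here $\chi_1$ is a radial cutoff, equal to $1$ for $\varrho\le\varrho_1$, and $d\chi_1$ is supported where $J^2<\min\supp\eta$. We take $\chi=1$ near $\supp\chi_1$. The functional calculus is performed after extending $P$ from a ball containing $\supp\chi_1$ to a closed rotationally symmetric manifold. By \cite{St}, $B_0$ is a pseudo-differential operator with principal symbol $b_0$. The commutator $[P,B_0]$ is smoothing, since the middle factor commutes with $P$ and is microlocally trivial over $\supp d\chi_1$.

Let $B_1$ be a symmetric quantization of $b_1$ with kernel supported in $\{\chi=1\}^2$, and let $B=B_0+B_1$. Then $\cL^*B$ has order $2s-2$ and principal symbol
\[
 H_pb_1+\tfrac12\Delta_eb_0=\tfrac12\overline{\Delta_eb_0}\ge0 .
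\]
The sharp G{\aa}rding inequality gives $\ip{\cL^*Bu}u\ge-C\|\chi u\|_{H^{s-3/2}}^2$. Put $s'=\max\{s-1/2,0\}<\siso$. By \eqref{ito} and \eqref{main},
\[
 \E\ip{BX(t)}{X(t)}\ge\ip{BX_0}{X_0}-C\|X_0\|_{H^{s'}}^2\qquad\text{for all }t .
\]

Let $X_0\in C_c^\infty$ be a normalized wave packet of frequency $\lambda$, centred at a point of $K$ with $y=1$. The right side is at least $c\lambda^{2s}-C\lambda^{2s'}$, which is positive for large $\lambda$. For this datum,
\[
 \inf_{t\ge0}\E\|\chi X(t)\|_{H^s}^2>0 .
\]
Interpolating between $L^2$ and $H^m$ and using \eqref{poly}, we obtain $\E|\chi X(t)|_2^2\ge ct^{-sm/(m-s)}$ for $t\ge1$. For large $m$ this gives the first assertion. On the other hand, $\E|\chi X(t)|_2^2\to0$ by Theorem \ref{Thm-main}$(iii)$. Interpolation between $L^2$ and $H^\sigma$ then forces $\E\|X(t)\|_{H^\sigma}^2\to\infty$.

$(ii)$. Define $B_h$ like $B_0$, with $v(h^2P)$ in place of $(1+P)^s$, where $v\in C_c^\infty(0,\infty)$ is real and $v(1)=1$. Then $\|\cL^*B_h\|\le Ch^2$. For the wave packet above with $\lambda=1/h$, it follows that $\E\ip{B_hX}X\ge c$ for $t\le ch^{-2}$. Since $|\ip{B_hu}u|\le Ch^{2\sigma}\|\chi u\|_{H^\sigma}^2$, we get
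\[
 \E\int_0^\infty\|\chi X\|_{H^\sigma}^2dt\ge ch^{-2-2\sigma},\qquad\|X_0\|_{H^s}^2\le Ch^{-2s}.
\]
So the estimate requires $\sigma\le s-1$. Without noise, $\|\cL^*B_h\|=O(h^\infty)$, and the time $h^{-2}$ may be replaced by any power of $1/h$. \hfill$\square$

\section{Applications}\label{Sec-App}

\subsection{Stochastic nonlinear Schr\"odinger equations with trapping}

Consider
\begin{equation}\label{snls}
 dX=-iPX\,dt+i\vartheta|X|^{2n}X\,dt-\mu X\,dt+X\,dW,
\end{equation}
where $\vartheta=\pm1$ and $n\ge1$ is an integer. In \cite{Zh}, local well-posedness with variable coefficients is obtained under a smallness condition on $a-I$ which excludes trapping. For small regular data, we obtain global solutions in trapping geometries.

\begin{theorem}
Assume $(A0)$, $(A1)$, and let $d/2+1<s<s_*$. For $X_0\in H^s$, with probability at least $1-C\|X_0\|_{H^s}^2$ the solution of \eqref{snls} is global and bounded in $H^s$, and $e^{-it\Delta}X(t)$ converges in $L^2$.
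\end{theorem}

This range of $s$ is nonempty whenever $K$ has measure zero. For isotropic noise, it is also nonempty for the stable traps of Example \ref{Ex-trap} with $y_0$ close to $1$. We do not treat large data, or geometries with $s_*\le d/2+1$.

\medskip
{\bf Proof.} The nonlinearity is locally Lipschitz on $H^s$. So there is a unique maximal solution, which exists as long as its $H^s$ norm stays bounded. Let $\eta\in(0,1)$. We may assume $\|X_0\|_{H^s}<\eta$. Let $\zeta$ be the first time at which $\|X\|_{H^s}^2$ or $\int_0^t\|X\|_{L^\infty}^2dt'$ reaches $\eta^2$.

Apply Proposition \ref{Prop-inh} to the linear equation with $F=i\vartheta|X|^{2n}X\,1_{t<\zeta}$, whose solution equals $X$ up to time $\zeta$. We have $\|F\|_{H^s}\le C\eta^{2n-1}\|X\|_{L^\infty}^21_{t<\zeta}$. With $I=\E\int_0^\zeta\|X\|_{L^\infty}^2dt\le\eta^2$, this gives
\[
 \cN\le\|X_0\|_{H^s}^2+C\eta^{2n}I .
\]
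Since $W^{s-2,2^*}\subset L^\infty$, we also have $I\le C\cN$. For a fixed small $\eta$, we get $\cN\le2\|X_0\|_{H^s}^2$. By \eqref{weak} and Chebyshev's inequality, $\PP(\zeta<\infty)\le C\|X_0\|_{H^s}^2$. On $\{\zeta=\infty\}$, the conclusion follows from Proposition \ref{Prop-inh}. \hfill$\square$

\subsection{Open quantum systems}

\begin{corollary}
Assume $(A0)$, $(A1)$. Let $\rho_0\ge0$ be of trace class, and let $\rho_t$ solve
\[
 \p_t\rho=-i[P,\rho]-\frac12\sum_j[e_j,[e_j,\rho]] .
\]
Then $e^{-it\Delta}\rho_te^{it\Delta}$ converges in trace norm as $t\to\infty$.
\end{corollary}

{\bf Proof.} For $\rho_0$ of rank one, this follows from the mean square convergence in Theorem \ref{Thm-main}$(iii)$. The general case follows by spectral decomposition and conservation of the trace. \hfill$\square$

\medskip
Thus the particle escapes with probability one, at any coupling. No Kato smoothness of the $e_j$ with respect to $P$ is required, in contrast with \cite{FFFS}. Theorem \ref{Thm-main}$(iii)$ also shows that the martingale $|X(t)|_2^2$ is uniformly integrable. Hence the physical probability law of \cite{BG} is absolutely continuous with respect to $\PP$ on the whole time axis, with density $|X_+|_2^2/|X_0|_2^2$.

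\section{Appendix}

{\bf Proof of Example \ref{Ex-noise}$(ii)$.} Let $\Sigma=\{p=1,\ x\in B\}$, and let $x(t,z)$ be the base point of $\Phi_tz$. For distinct $z,z'\in\Sigma$, consider the linear forms
\[
 e\mapsto e(x(t,z))-e(x(t,z')).
\]
For $z\in\Sigma$ and a unit vector $\dot z\in\R^{2d}$, consider the linear forms
\[
 e\mapsto\nabla e(x(t,z))\cdot d_zx(t,z)\dot z .
\]
In both cases, the forms corresponding to distinct small $t>0$ are linearly independent. Indeed, for small $t>0$ the two geodesic arcs are injective and disjoint, and $d_zx(t,z)\dot z\ne0$.

The parameters $\omega=(z,z')$ or $\omega=(z,\dot z)$ range over manifolds of dimension $4d-2$. Cover them by countably many small compact sets $S$. For each $S$, choose $m=4d$ times, with forms $l_{1,\omega},\dots,l_{m,\omega}$, and functions $\phi_1,\dots,\phi_m\in C_c^\infty(B)$, such that the matrix $(l_{i,\omega}(\phi_k))$ is invertible for $\omega$ near $S$.

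The set of $e$ annihilated by all the $l_{i,\omega}$ for some $\omega\in S$ is closed. It also has empty interior. Indeed, given $e$ and $\omega$, there is exactly one $c=c(\omega)\in\R^m$ for which $e+\sum c_k\phi_k$ is annihilated. The map $\omega\mapsto c(\omega)$ is smooth, so its image has measure zero. Assumption (A1) holds outside the union of these countably many nowhere dense sets. \hfill$\square$

\begin{lemma}\label{Lem-SL}
In Example \ref{Ex-trap}, the following holds.

$(i)$. $0<\Lambda<\infty$, and $\Lambda$ can be made arbitrarily large or small by the choice of $J$.

$(ii)$. For each $\Lambda'>\Lambda$ there is a smooth $\eta\ge0$, with compact support in $(y_0,1]$, such that $\eta(1)>0$ and $\mathcal A\eta+\Lambda'\eta\ge0$.
\end{lemma}

{\bf Proof.} On $\{p=1,\ \varrho<\varrho_1\}$, the function $y$ is a proper submersion over $(y_0,1)$. So $\mathsf m$ and $\mathsf n$ are smooth and positive there.

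We compute them for orbits which stay in the round part. Write a unit tangent vector of $\mathbb S^d\subset\R^{d+1}$ as an orthonormal pair $(\mathbf x,\mathbf v)$, with components $\mathbf x_0,\mathbf v_0$ along the axis. Then $1-y=\mathbf x_0^2+\mathbf v_0^2$ and $|\nabla_vy|^2=4\mathbf v_0^2\,y$. The pair $(\mathbf x_0,\mathbf v_0)$ is distributed like two coordinates of a uniform point of $\mathbb S^d$. Hence, for these orbits, and in particular near $y=1$,
\begin{equation}\label{mn}
 \mathsf m=c\,y^{(d-3)/2},\qquad\mathsf n=2c\,(1-y)\,y^{(d-1)/2}.
\end{equation}

In the definition of $\Lambda$, replacing $u$ by its quadratic mean over rotations does not increase the energy. So $\Lambda$ is the infimum of $\int\mathsf nu'^2/\int\mathsf mu^2$ over functions $u(y)\ge0$ which define elements of $\cH$. Such a function tends to zero as $y\downarrow y_0$, because $y$ is a local coordinate near the points with $\varrho=\pi/2$ and $y=y_0$. By truncation, we may assume that $u$ is bounded and vanishes near $y_0$.

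$(i)$. Clearly $\Lambda<\infty$, and $\Lambda>0$ by \eqref{coer}. As $y_0\to1$, each fibre of $K\cap\{p=1\}$ lies in an equatorial band whose width tends to zero. So $\Lambda\to\infty$ by the Poincar\'e inequality on the fibres.

For small $y_0$, choose $J=\sin$ wherever $\varrho<\varrho_1$ and $J^2\ge2y_0$. Then \eqref{mn} holds for $y>2y_0$. The test function
\[
 u=\min\big\{1,\ 2\log_+(y/2y_0)/|\log y_0|\big\}
\]
shows that $\Lambda\to0$ as $y_0\to0$, since $d\ge3$.

$(ii)$. Let $\Lambda<\Lambda_1<\Lambda'$. By \eqref{mn}, the equation $\mathcal A\phi=-\Lambda_1\phi$ is hypergeometric near $y=1$. It has a solution which is smooth on $(y_0,1]$, with $\phi(1)=1$. If $\phi$ had no zero, then for all $u$ as above we would have
\[
 \int\mathsf nu'^2-\Lambda_1\int\mathsf mu^2=\int\mathsf n\phi^2\big((u/\phi)'\big)^2\ge0,
\]
with no boundary term since $\mathsf n(1)=0$. This contradicts $\Lambda<\Lambda_1$.

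Let $y_1>y_0$ be the largest zero of $\phi$, so that $\phi'(y_1)>0$. Set $\eta=\phi\,e^{-\ve/\phi}$ on $(y_1,1]$, and $\eta=0$ elsewhere. This function is smooth, and on $(y_1,1]$,
\[
 \mathcal A\eta+\Lambda'\eta=e^{-\ve/\phi}\Big((\Lambda'-\Lambda_1)\phi-\Lambda_1\ve+\frac{\ve^2}{\phi^3}\,\frac{\mathsf n}{\mathsf m}\,\phi'^2\Big).
\]
The bracket is nonnegative where $(\Lambda'-\Lambda_1)\phi\ge\Lambda_1\ve$. Elsewhere $y$ is close to $y_1$, and the last term is at least $c/\ve$. Any sufficiently small $\ve$ therefore works. \hfill$\square$

\end{document}
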